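\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\defi}[1]{\textbf{\emph{#1}}}
\newcommand{\mass}{\operatorname{mass}}

\title{The Quadratic Price of History Independence\\ in Two-Choice Load Balancing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal recourse of (strongly) history-independent two-choice load balancing. Suppose that $n$ bins of capacity $b$ hold up to $(1-\eps)bn$ balls, and let $L=1+\log_b\min\{n,\eps^{-1}\}$. Whenever $b$ is at least a large constant times the capacity needed for an allocation to exist, the optimal expected recourse is $\Theta(L^2)$. Without history independence, the optimal amortized recourse is $\Theta(L)$. In particular, history-independent cuckoo hashing with buckets of size $\Theta(\log\eps^{-1})$ takes $\Theta((\log\eps^{-1}/\log\log\eps^{-1})^2)$ moves per operation, and perfect balance at average load $\mu\ge C\log n$ takes $\Theta((1+\log_\mu n)^2)$.
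\end{abstract}

\section{Introduction}

A data structure is \defi{(strongly) history independent} \cite{Mic,NT} if snapshots of its state reveal only what it contained when the snapshots were taken. For the problems considered here, this is equivalent to requiring that the state be a function of the current contents and the random tape \cite{HHMPR}. The notion began as a privacy guarantee. It has also become a design tool, because a structure with no memory of the past cannot be hurt by elements that are deleted and later return. A basic question is how much efficiency the requirement costs.

In this paper, we answer that question for two-choice load balancing: history independence squares the optimal recourse.

\paragraph{Two-choice load balancing.}
A set of at most $m$ balls changes by insertions and deletions. Each ball $x$ must sit in one of two independent, uniformly random bins $h_1(x),h_2(x)\in[n]$, and no bin may hold more than $b$ balls. The \defi{recourse} of an operation is the number of balls it moves. We write $m=(1-\eps)bn$ with $0\le\eps\le1/2$. In scheduling, one studies the \defi{overload} $b-\mu$, where $\mu=m/n$. In hashing, the same problem is bucketized cuckoo hashing at load factor $1-\eps$. Our bounds depend on
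\[
\Lambda=\min\{n,\eps^{-1}\}\qquad\text{and}\qquad L=1+\log_b\Lambda .
\]
About an $e^{-2\mu}$ fraction of the bins are chosen by no ball, so even the static problem requires $b=\Omega(\log\Lambda)$.

\paragraph{Past work: Two independent choices.}
Statically, capacity $O(\log\eps^{-1})$ suffices \cite{DW}, and perfect balance is possible once $\mu$ is a large multiple of $\log n$ \cite{CRS}. Much less is known under history independence. Naor, Segev, and Wieder \cite{NSW} obtained constant expected recourse for $\mu\le1/2-\Omega(1)$. Bender, Kuszmaul, Shi, and Silver \cite{BKSS} handled every $\mu$, with overload $O(1)$ and expected recourse $O(\log\log\mu)$. They conjectured that this is optimal, and they asked for a superconstant lower bound. Their algorithm needs a large constant amount of slack per bin, so it does not apply when $\eps\le1/b$. This excludes both perfect balance and space-efficient cuckoo hashing with small buckets.

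\paragraph{Past work: Other kinds of choices.}
If bins have capacity one and every ball may use every bin, then the optimal history-independent recourse is $\Theta(\log\Lambda)$. The upper bound is due to Berger et al.~\cite{BKPTW}. Kuszmaul \cite{Kus} proved a nearly tight lower bound, and Li, Liang, Yu, and Zhou \cite{LLYZ} proved a tight one. Very recently, Krapivin and Kuszmaul \cite{KK} introduced braided cuckoo hashing, in which the two choices are strongly \emph{correlated}. At $\eps=n^{-\Theta(1)}$ and $b=\Theta(\log n)$, their table is history independent and has $O(\log n)$-time updates.

\subsection{This Paper: The Price of History Independence}

Our main result is a pair of matching bounds.

\begin{thm}\label{thm:main}
For every constant $\kappa$ there is a constant $C$ such that the following hold whenever $b\ge C\log\Lambda$ and $n$ is sufficiently large.
\begin{enumerate}
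\item[(a)] There is a history-independent two-choice algorithm with expected recourse $O(L^2)$ that, on each set of balls, has maximum load at most $b$ with probability $1-O(n^{-\kappa})$.
\item[(b)] Every history-independent two-choice algorithm that, on each set of balls, has maximum load at most $b$ with probability at least $1-1/n$ has expected recourse $\Omega(L^2)$.
\end{enumerate}
\end{thm}

The table lists three cases. Its last column comes from Theorem~\ref{thm:dependent} below.

\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{l|c|c}
& history independent & history dependent\\\hline
Cuckoo hashing, $b=\lceil C\log\eps^{-1}\rceil$, $\eps\ge1/n$
 & $\Theta\big((\frac{\log\eps^{-1}}{\log\log\eps^{-1}})^2\big)$
 & $\Theta\big(\frac{\log\eps^{-1}}{\log\log\eps^{-1}}\big)$\\
Perfect balance, $b=\mu\ge C\log n$
 & $\Theta((1+\log_\mu n)^2)$ & $\Theta(1+\log_\mu n)$\\
$b=\lceil\mu\rceil+1$, $\mu$ above a constant & $\Theta(1)$ & $\Theta(1)$
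\end{tabular}
\end{center}

The last row shows that the conjecture of \cite{BKSS} fails. The obstruction to history independence appears only when $\eps=b^{-\omega(1)}$. The first row shows that the correlation between the choices in \cite{KK} is necessary for a history-independent table with their update time.

\paragraph{Warmup: Dropping history independence.}
Section~\ref{sec:dependent} establishes the point of comparison, using standard arguments about augmenting paths in expanders.

\begin{thm}\label{thm:dependent}
In the setting of Theorem~\ref{thm:main}, if history dependence is allowed, then the optimal amortized expected recourse on oblivious sequences of at least $m$ operations is $\Theta(L)$.
\end{thm}

Amortization does not help a history-independent algorithm, since an adversary can alternate between the worst two neighboring sets. Thus the separation holds within one cost measure.

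\paragraph{A lower bound: Paying for a long path at every scale.}
In Section~\ref{sec:lower}, we consider the moves caused by one insertion and ask how many other updates each of them survives. There are $\Omega(L)$ well-separated scales for this lifetime. Charging separately for each scale is familiar from lower bounds such as \cite{LLYZ}. The new point is that each scale costs $\Omega(L)$ moves, because small subgraphs of a random graph are nearly forests. The proof works for any number of choices.

\paragraph{An algorithm: The Wired Funnel.}
In Section~\ref{sec:upper}, we pass excess balls through geometrically shrinking levels of bins, leaving the free space in the smallest level. Such layouts appear in filter hashing \cite{FPSS} and in \cite{KK}, where the hash functions are designed to connect consecutive levels. With uniform choices, we must build the connections from paths of length $O(L)$, and the paths consist of balls that come and go. We also add shortcuts, so that an update uses only $O(L)$ connections. Two further ingredients are adapted from earlier work: trimming a bin by evicting balls whose destinations are still random \cite{BKSS}, and repairing failures one connected component at a time \cite{NSW,BKSS}.

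\section{Preliminaries}

\paragraph{The model.}
We follow \cite{BKSS}. Balls come from an infinite universe, although $2m$ balls suffice for Theorem~\ref{thm:main}(b). Hash functions are fully random. A history-independent algorithm maps the current set, the hash functions, and a random tape to an allocation. The allocation is \defi{feasible} if all loads are at most $b$. Two sets are \defi{neighbors} if they differ in one ball. The recourse between them is one plus the number of common balls that are allocated differently. The \defi{expected recourse} of the algorithm is the maximum expectation of this quantity over all pairs of neighbors. We do not restrict running time.

\paragraph{Conventions.}
Logarithms are base two, and we assume $\kappa\ge10$. A probability is \defi{negligible} if it is $O((bn)^{-\kappa})$. An event holds \defi{with overwhelming probability} (w.o.p.) if it fails with negligible probability. An operation moves $O(bn)$ balls, so negligible events may be ignored when bounding expected recourse. We use Chernoff bounds freely. We also use McDiarmid's inequality \cite{McD}: a function of $N$ independent variables, each of which can change it by at most $c$, deviates from its mean by $t$ with probability at most $2e^{-2t^2/(Nc^2)}$. Apart from $n,m,b,\eps,\Lambda,L,\kappa,C$, notation is local to each section.

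\section{The History-Dependent Baseline}\label{sec:dependent}

For a feasible allocation, let $U_j$ be the set of bins from which no chain of at most $j$ evictions reaches a non-full bin.

\begin{lemma}\label{lem:distance}
Fix a set of between $0.98bn$ and $bn-\max\{1,\eps bn/2\}$ balls. There is a $j_0=O(L)$ such that, w.o.p., a feasible allocation exists and every feasible allocation satisfies $|U_{j_0+i}|\le nb^{-i/2}$ for all $i\ge0$.
\end{lemma}
\begin{proof}
The following two facts hold w.o.p.
\begin{enumerate}
\item[(i)] If $A\subseteq A'$ and at least $b|A|/2$ balls have one choice in $A$ and the other in $A'$, then $|A'|\ge\min\{\sqrt b|A|,n/20\}$.
\item[(ii)] Every set of $\alpha n\ge n/(2\Lambda)$ bins contains a choice of at least $0.97(2\alpha-\alpha^2)bn$ balls.
\end{enumerate}
A violation of (i) with $|A|=a$ and $|A'|=u$ has probability at most $(2en/u)^u(4eu/n)^{ba/2}\le(4eu/n)^{ba/4}$. A violation of (ii) by $a$ bins has probability at most $(2e\Lambda)^ae^{-\Omega(ba)}$. Both bounds have negligible sums.

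A set $U$ containing both choices of more than $b|U|$ balls would have size at least $n/20$ by (i), and its complement would then violate (ii). So a feasible allocation exists, by Hall's theorem.

Let $A_j=[n]\setminus U_j$, so that $|A_0|\ge n/(2\Lambda)$. Every ball with a choice in $A_j$ is stored in $A_{j+1}$. While $|A_j|<n/20$, fact (ii) shows that at least $b|A_j|/2$ of these balls are stored outside $A_j$, so (i) applies to $A_j\subseteq A_{j+1}$. Hence $|A_j|\ge n/20$ after $O(L)$ steps. By (ii), each step takes the density $\alpha$ of $A_j$ to at least $0.97(2\alpha-\alpha^2)$, so $|U_j|<n/20$ after $O(1)$ more steps. Finally, the bins of $U_{j+1}$ are full, and their balls have both choices in $U_j$. From this point on, (i) gives $|U_{j+1}|\le|U_j|/\sqrt b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dependent}]
For the upper bound, we may assume $\eps\le1/100$, and we pad with dummy balls so that $m-1$ or $m$ balls are present. We insert along a shortest eviction chain. By Lemma~\ref{lem:distance}, this fails with negligible probability. After a failure, we recompute an optimal allocation from scratch at each step until it is feasible again.

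If $\eps bn<2$, then $\Lambda=n$ and every chain has length $O(L)$. Otherwise, we work in phases of $k=\lfloor\eps bn/2\rfloor$ operations and leave deleted balls in place until the phase ends. Within a phase, each $U_j$ only grows, by the usual monotonicity of shortest augmenting paths. A ball whose insertion caused more than $j$ evictions therefore has both choices in the final $U_j$. The phase costs at most $k+\sum_j\min\{k,b|U_j|\}=O(kL)$.

For the lower bound, fill the system and then alternate deletions with insertions of new balls. Before such an insertion, at most $2bn/\Lambda$ bins are non-full. View the balls as edges between bins. By Chernoff and union bounds, w.o.p.\ every set of $u\ge n/\Lambda$ bins has $O(bu)$ neighbors. So, for large $L$, at most $n/4$ bins lie within some distance $\Omega(L)$ of a non-full bin. With probability at least $1/2$, both choices of the new ball avoid these bins.
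\end{proof}

\section{The Lower Bound}\label{sec:lower}

In this section, each ball has $d\ge2$ independent uniform choices, and $b\ge1$ is arbitrary.

\begin{thm}\label{thm:lower}
Let $\beta=bd\log\Lambda$ and $\lambda=\log_\beta\Lambda$. A history-independent $d$-choice algorithm that is feasible on each set with probability at least $1-1/n$ has expected recourse $\Omega(\lambda^2)$.
\end{thm}

Let $R\ge1$ be the expected recourse. We may assume that $\lambda$ exceeds a large constant and that $R\le\lambda^2$. Note that $\beta\ge\lambda$ and $\Lambda=\beta^\lambda$. Here $o(1)$ refers to $\lambda\to\infty$.

\subsection{Lower Bound Overview}

Let $k$ balls be present or absent at random, and freeze all the others. Inserting one of the $k$ balls pushes a unit of flow through the graph of choices. We cut the relevant part of this graph into pieces, each of which is responsible for at most $q$ of the balls.

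The flow has to leave these pieces, since they contain almost no free space. It can do so by two kinds of edges. There are only about $k/q$ edges of the first kind. Each holds one bit, so it can carry on average only about $\sqrt q$ of the flows for which it is responsible. Most of the flow must therefore use the second kind. But any given edge is of the second kind with probability only $O(1/\lambda)$. Hence a typical insertion changes $\Omega(\lambda)$ edges. We will arrange that different values of $k$ count different edges.

\subsection{Setting Up the Scales}

Fix $N=2m-2\lceil m^{2/3}\rceil$ balls, and identify their subsets with vectors $x\in\{0,1\}^N$. Let $G$ be the bipartite multigraph joining each of these balls to its $d$ choices.

\begin{lemma}\label{lem:sparse}
With probability $1-o(1)$:
\begin{enumerate}
\item[(a)] for $u\ge n/\Lambda$, every set of at most $u$ vertices meets at most $\beta^2u$ edges;
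\item[(b)] every set of $u\le n\Lambda^{-1/16}$ vertices spans at most $(1+100/\lambda)u$ edges.
\end{enumerate}
\end{lemma}
\begin{proof}
Balls have degree $d$. The total degree of $u$ bins is binomial with mean at most $2bdu$, and there are at most $(e\Lambda)^u$ sets of $u\ge n/\Lambda$ bins. A Chernoff bound gives (a). For (b), put $j=\lceil100u/\lambda\rceil$. Some $u$ vertices span $u+j$ edges with probability at most
\[
\binom{N+n}{u}\binom{du}{u+j}\Big(\frac un\Big)^{u+j}
\le(3e^2bd)^u\Big(\frac{edu}{n}\Big)^j
\le\beta^{u-\lambda j/20}\le\beta^{-4u}.
\]
Now sum over $u\ge1$.
\end{proof}

Let $f_e(x)\in\{0,1\}$ indicate whether the allocation of $x$ uses edge $e$. Among parallel edges we use the first, and if $|x|>m$ we send every ball to its first choice. Let $\ell_v(x)$ be the load of bin $v$. Write $x^i$ for $x$ with coordinate $i$ flipped, and define
\[
P_i(x)=\{e:f_e(x)\ne f_e(x^i)\}.
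\]
This set does not depend on $x_i$, and it always contains an edge at ball $i$.

Let $x$ and $i$ be uniform. Then $|x|<m$ except with probability $e^{-\Omega(m^{1/3})}$. Averaging also over the hash functions and the tape, we have $\E|P_i(x)|\le2R+o(1)$ and
\[
\E\sum_v|\ell_v(x)-b|=bn-\E|x|+2\,\E\sum_v(\ell_v(x)-b)^+
\le\eps bn+\lceil m^{2/3}\rceil+2m/n+o(1).
\]
By Markov's inequality, we can fix the hash functions and the tape so that Lemma~\ref{lem:sparse} holds and
\begin{equation}\label{eq:fixed}
\bar R:=\E_{x,i}|P_i(x)|\le10R\le\beta^3/2,
\qquad \E_x\sum_v|\ell_v(x)-b|\le\beta n\Lambda^{-1/3}.
\end{equation}

For $1\le r\le T:=\lfloor\lambda/128\rfloor$, let $k_r=n\Lambda^{-1/4}\beta^{16r}\le n\Lambda^{-1/8}$. Let $J_r$ contain each ball independently with probability $k_r/N$, and let $z_r$ be the indicator vector of a uniform subset of $J_r$. These choices are independent across $r$ and independent of $x$.

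The \defi{rank} of an edge $e\in P_i(x)$ is the least $r$, if any, for which $e\notin P_i(x\oplus z_r)$. Let $\rho_r$ be the expected number of rank-$r$ edges in $P_i(x)$, for uniform $i$. Then $\sum_r\rho_r\le\bar R$. Theorem~\ref{thm:lower} is therefore a consequence of the following proposition.

\begin{prop}\label{prop:scale}
For every $r\in[T]$, we have $\rho_r=\Omega(\lambda)$.
\end{prop}

\subsection{Cutting the Graph into Pieces}

\begin{lemma}\label{lem:cut}
Give the vertices of $G$ nonnegative integer weights with total $W\le n\Lambda^{-1/10}$, and let $q\ge1$. There is a random set $Z$ of at most $2W/q$ vertices, and a random family of disjoint vertex sets avoiding $Z$, called \defi{pieces}, such that:
\begin{itemize}
\item each piece has weight at most $q$, and each vertex of positive weight lies in $Z$ or in a piece;
\item each edge is \defi{cut}, meaning that it leaves a piece and has no endpoint in $Z$, with probability $O(1/\lambda)$.
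\end{itemize}
\end{lemma}
\begin{proof}
Choose $t$ uniformly from $\{0,\dots,\lfloor\lambda/100\rfloor\}$. Let $U$ consist of the vertices within distance $t$ of a vertex of positive weight. Any edge leaves $U$ for at most one value of $t$. By Lemma~\ref{lem:sparse}(a), $|U|\le n\Lambda^{-1/10}\beta^{3t}\le n\Lambda^{-1/16}$.

By Lemma~\ref{lem:sparse}(b) and Hall's theorem, there is a fractional matching from the edges of $G[U]$ to their endpoints in which each edge has value $1/(1+100/\lambda)$. Write it as a convex combination of integral matchings, and sample one. The matched edges form a graph $H$ on $U$ with at most one cycle per component. Each edge of $G[U]$ is missing from $H$ with probability at most $100/\lambda$.

In each component of $H$ of weight more than $q$, delete a vertex of the cycle, if there is one. Root the resulting trees, and repeatedly delete a lowest vertex whose subtree has weight more than $q$. Each of these two stages deletes at most $W/q$ vertices. Let $Z$ be the deleted vertices, and let the pieces be the components of $H-Z$. A cut edge either leaves $U$ or is missing from $H$.
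\end{proof}

\subsection{Proving Proposition~\ref{prop:scale}}

Fix $r$, and write $k=k_r$, $J=J_r$, $y=x\oplus z_r$, and $q=\beta^{12}$. The vector $y$ is uniform and independent of $J$. For $i\in J$, let $A_i$ be the set of endpoints of the edges of $P_i(y)$. Give each vertex a weight equal to the number of sets $A_i$ containing it. The total weight satisfies $\E W\le2k\bar R\le k\beta^3$.

If $W\le n\Lambda^{-1/10}$, apply Lemma~\ref{lem:cut} with fresh randomness. Otherwise, which has probability $o(1)$, take $Z=\emptyset$ and no pieces. Let $X_i$ be the union of the pieces that meet $A_i$. We will use two observations.
\begin{itemize}
\item Each vertex lies in at most $q$ of the sets $X_i$. Hence each edge leaves at most $2q$ of them.
\item Let $\mathcal F$ consist of $J$, $y$, $Z$, and the pieces. Given $\mathcal F$, the vector $x$ is uniform on the subcube that agrees with $y$ outside $J$. For $i\in J$, the vector $x^i$ has the same conditional distribution.
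\end{itemize}

For a function $f$ on $\{0,1\}^N$, let $\partial_if(x)$ be its value with $x_i=1$ minus its value with $x_i=0$. The number of present balls in a vertex set, minus the total load of its bins, is a signed sum of $f_e$ over the edges leaving the set. Therefore
\begin{equation}\label{eq:flow}
\mathbf 1[i\in X_i]=\sum_{\text{bins }v\in X_i}\partial_i\ell_v(x)
+\sum_{e\text{ leaving }X_i}\pm\,\partial_if_e(x),
\end{equation}
where the signs are determined by $\mathcal F$. Sum \eqref{eq:flow} over $i\in J$ and take expectations.

Since $i\in A_i$, we have $i\in X_i$ unless $i\in Z$ or $W$ is too large. The first exception costs $\E|Z|\le2k\beta^{-9}$. The second costs $o(k)$ by Cauchy--Schwarz, as $\E|J|^2\le2k^2$. So the left side is $(1-o(1))k$. We split the right side into four parts.

\paragraph{Part 1: Changes in load.}
We have $|\partial_i\ell_v(x)|\le|\ell_v(x)-b|+|\ell_v(x^i)-b|$. By the two observations and \eqref{eq:fixed}, these terms contribute at most $2q\beta n\Lambda^{-1/3}=o(k)$.

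\paragraph{Part 2: Edges meeting $Z$.}
Up to sign, the numbers $\E[\partial_if_e\mid\mathcal F]$ for $i\in J$ are twice the degree-one Fourier coefficients of $f_e$ on the subcube. Since $f_e$ has variance at most $1/4$, their squares sum to at most $1$. By Cauchy--Schwarz, each edge contributes at most $\sqrt{2q}$ in total. By Lemma~\ref{lem:sparse}(a), the edges meeting $Z$ contribute at most
\[
\sqrt{2q}\cdot\beta^2\,(\E|Z|+n/\Lambda)=O(k/\beta+\beta^8n/\Lambda)=o(k).
\]

Every remaining nonzero term has absolute value one and comes from a cut edge $e\in P_i(x)$ that leaves $X_i$. Such an edge is not in $P_i(y)$, because $A_i\subseteq X_i\cup Z$. So its rank is at most $r$.

\paragraph{Part 3: Cut edges of smaller rank.}
Let $D_s(x)=\{e:f_e(x)\ne f_e(x\oplus z_s)\}$. Flipping the coordinates of $z_s$ one at a time shows that $\E|D_s(x)|\le k_s\bar R$. An edge of rank $s$ in $P_i(x)$ lies in $D_s(x)\cup D_s(x^i)$. For $s<r$, the vector $z_s$ is independent of $(x,\mathcal F)$. By the two observations, these edges contribute at most
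\[
4q\bar R\sum_{s<r}k_s=O(k/\beta)=o(k).
\]

\paragraph{Part 4: Cut edges of rank $r$.}
The ranks in $P_i(x)$ do not depend on the $i$-th coordinate of any $z_s$, so they are independent of the event $i\in J$. Thus the expected number of pairs $(i,e)$ with $i\in J$ and $e$ of rank $r$ in $P_i(x)$ is $k\rho_r$. Given $x$ and all the $J_s$ and $z_s$, each edge is cut with probability $O(1/\lambda)$. This part contributes $O(k\rho_r/\lambda)$.

\medskip
Altogether, $(1-o(1))k\le O(k\rho_r/\lambda)$. This proves Proposition~\ref{prop:scale}, and with it Theorem~\ref{thm:lower}. \qed

\section{Matching the Lower Bound: The Wired Funnel}\label{sec:upper}

\subsection{Wired Funnel Overview}

Every ball starts in its first choice. A \emph{wire} is a chain of balls, each of whose second choice is the first choice of the next. Moving the whole chain transfers one unit of load from one end to the other. We split the bins into shrinking levels, and each bin uses its wires to pass everything above height $b$ to later levels. The bins of those levels make room in advance by evicting a fixed number of balls.

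An update changes by one the number of wires that some bin uses. This change travels through the levels without growing. Each bin needs $\Theta(b)$ wires in order to fail with probability only $e^{-\Omega(b)}$, so the levels can shrink only by a constant factor, and there are $\Theta(\log\Lambda)$ of them. To avoid visiting them all, we give each bin a few \emph{express} wires that skip up to $\Theta(\log b)$ levels. We order the wires so that the last one in use is typically an express wire. A final repair step deals with the rare bins at which the scheme fails.

\subsection{Wired Funnel Full Description}

\paragraph{Constants.}
We choose constants in the order $Q,\eta,A,C_1,C$. Here $Q$ is a large power of $16$, $\eta$ is small, and the others are large. Hidden constants do not depend on $A$, $C_1$, or $C$. Since $b\ge C$, the capacity is large compared to all hidden constants. Set
\[
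a=\lfloor\eta b\rfloor,\qquad \zeta=\frac{\eta}{20Q^2},\qquad
w=\lceil b^{0.8}\rceil,\qquad \tau=\lceil0.1\log_Qb\rceil,\qquad
\delta=(b\Lambda)^{-A}.
\]
Let $B$ be the largest power of two that is at most $b/16$. Because $b\ge C\log\Lambda$, each quantity of the form $e^{-\Omega(b)}$ below is at most $\delta^2$.

We say that the system is \defi{dense} if $b\ge C_1\log n$. In that case $e^{-\Omega(b)}$ is negligible, even after a union bound over the bins. Otherwise the system is \defi{sparse}. In that case $\Lambda\le n^{C_1/C}$, so $\eps n\ge1$ and $\delta\ge n^{-0.01}$.

\paragraph{Levels.}
Let $N_*=\max\{1,\lfloor\min\{\eps,1/Q\}n\rfloor\}=\Theta(n/\Lambda)$, and let $T\ge1$ be the largest integer with $N_*Q^T\le n$. Put $N_0=n$, $N_r=N_*Q^{T-r}$ for $1\le r\le T$, and $N_{T+1}=0$. Partition the bins into \defi{levels} $V_0,\dots,V_T$ of sizes $n_r=N_r-N_{r+1}$. Note that $T=O(\log\Lambda)=O(b)$, and that $Te^{-\Omega(bn_r)}$ is negligible in both regimes.

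The \defi{stations} are level $T$ and the levels whose indices are multiples of $\tau$. There are $O(L)$ of them. Let $r^+$ be the first station after level $r$, and let $J_r=\sum_{j:\,j<r<j^+}n_j$. Then $J_r=O(b^{0.1}n_r)$, and $J_r=0$ at stations.

Let $\sigma=\lfloor a/2\rfloor N_T$ if $\eps n\ge1$, and let $\sigma=0$ otherwise. Pad the set of balls to size exactly $M=bn-\sigma\ge m$, using a prefix of a fixed list of dummy balls. Define
\begin{equation}\label{eq:nominal}
\theta=\frac{aN_1-\sigma}{n},\qquad
D_r=\frac{(a-\theta)N_{r+1}-\sigma-wJ_r}{n_r},\qquad
\bar I_r=\frac{(a-\theta)N_r-\sigma-wJ_r}{n_r}\quad(r\ge1),
\end{equation}
and $\bar I_0=0$. Here $D_r$ and $\bar I_r$ are the intended outflow and inflow of a bin in $V_r$. We have $0\le\theta\le a/Q$, $D_0=\theta$, and $D_T=-\sigma/N_T$. For $r<T$, we have $a/(4Q^2)\le D_r\le a$, and so $3\zeta b<D_r$.

\paragraph{Positions.}
Let $s_v$ be the number of balls with first choice $v$. If $s_v<b/2$, add \defi{filler} balls from a fixed list belonging to $v$ until it holds $\lceil b/2\rceil$ balls. Dummies and fillers take their hashes from the tape.

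Each bin has $4B$ \defi{labeled positions}. There are $B$ of each of four kinds, called \defi{relief}, \defi{exit}, \defi{transit}, and \defi{entry}, and each kind is indexed by $[B]$. In a fixed order, each labeled position takes the remaining ball of its bin that minimizes a hash function private to that position, as in \cite{BKPTW}. The other balls fill the \defi{spare positions} $1,2,\dots$ in a canonical order.

Let $g(p)$ be the second choice of the ball in position $p$. To \defi{move} $p$ is to send that ball to $g(p)$. We extend $g$ to unoccupied spare positions with fresh random values. The entries of $g$ are then independent and uniform, and independent of $s=(s_v)$.

\paragraph{Wires.}
For $r\ge1$, let $B_r=\min\{B,Q^{r/4}\}$, and split $[B]$ into blocks of size $B_r$. An \defi{$r$-node} is a bin together with a block. It owns the transit and entry positions of that bin with indices in the block. Each exit or transit position $p$ draws a uniform offset in $[B]$ from the tape, and it \defi{points to} the $r$-node of bin $g(p)$ whose block contains the offset.

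A \defi{route to level $r$} consists of an exit position, then some transit positions, and then an entry position $p$ with $g(p)\in V_r$. Each position must be owned by the $r$-node to which its predecessor points. The route \defi{ends} at $g(p)$. Its length must be at most $\ell_r=\Theta(1+r/\log b)$, where the constant is sufficiently large in terms of $Q$. We write $\ell=\ell_T=O(L)$, and we note that $\ell_r=O(B_r)$.

In a bin of $V_r$ with $r<T$, the first $\lceil64D_r\rceil$ exit positions are \defi{local} and target level $r+1$. The next $100w$ are \defi{express} and target level $r^+$. The \defi{candidate} of such a position is its shortest route to its target level, if there is one, with ties broken lexicographically by indices. Fix an order on the exit positions in which the target levels are nonincreasing. A candidate is a \defi{wire} if it shares no position with any earlier \emph{candidate}. In particular, wires are disjoint.

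The \defi{list} of a bin in $V_r$ consists of its first $\lfloor D_r\rfloor-w$ local wires (all of them, if it has fewer), then its express wires, and then its remaining local wires. For $r<T$, the bin is \defi{deficient} if it has fewer than $2D_r$ local wires.

\paragraph{The full algorithm.}
\begin{enumerate}
\item \textbf{Relieve.} Each bin outside $V_0$ activates its first $a$ relief positions. A relief position $p$ ends at $g(p)$. Let $c_v$ be the number of active ones that end at $v$.
\item \textbf{Funnel.} Process the levels in increasing order. For $v\in V_r$, let $I_v$ be the number of active wires ending at $v$, and let
\[
F_v=\max\{s_v,\lceil b/2\rceil\}+c_v+I_v-a\cdot\mathbf 1[r\ge1]-b .
\]
If $r<T$, activate the first $F_v$ wires of the list of $v$ (none if $F_v<0$, and all if the list is shorter).
\item \textbf{Move.} Call $v\in V_r$ \defi{bad} if it is deficient, or if one of its \defi{counts} $s_v,c_v,I_v$ differs by more than $\zeta b$ from $M/n$, $aN_1/n$, $\bar I_r$, respectively. Cancel the active relief positions and wires that end at bad bins, and move all the other active ones. \defi{Mark} each bin that is bad or is the origin of a canceled move.
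\item \textbf{Repair.} Each marked bin \defi{exposes} all its occupied spare positions. Each unmarked bin outside $V_T$ exposes its first spare position. The \defi{repair graph} has an edge from the bin of $p$ to $g(p)$ for each exposed $p$. In each component containing a marked bin, reallocate the exposed balls so that marked bins get at most $b/2$ of them and unmarked bins get at most one. Use the lexicographically first such allocation, and do nothing if there is none.
\end{enumerate}
The algorithm is history independent by construction. Given the offsets, the set of moved positions is a function of $(s,g)$.

A bin $v\in V_r$ that is not bad has no fillers, and by \eqref{eq:nominal} it satisfies $|F_v-D_r|\le3\zeta b$. If $r<T$, it therefore activates exactly $F_v$ wires. So, after Step 3, every unmarked bin outside $V_T$ has load exactly $b$. If $\sigma>0$, every unmarked bin in $V_T$ has load less than $b$.

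\subsection{Analyzing the Wires}

We first show that a constant fraction of the exit positions yield wires.

\begin{lemma}\label{lem:wires}
W.o.p.\ over the transit and entry positions, each local or express exit position yields a wire with probability at least $1/16$, whatever the outcomes of the earlier exit positions.
\end{lemma}
\begin{proof}
Fix a target level $r$, and let $\nu=nB/B_r$ be the number of $r$-nodes. Let $X_0$ be the set of nodes that own an entry position into $V_r$. Let $X_{j+1}$ be the set of nodes outside $X_0\cup\dots\cup X_j$ that own a transit position pointing into $X_j$. All failure probabilities in this proof sum to $e^{-\Omega(bn_r)}$.

Since $n_r/n\le B_r^{-4}$, Chernoff bounds give
\[
Bn_r/4\le|X_0|\le2\nu/B_r^3\qquad\text{and}\qquad|X_1|\le4\nu/B_r^2 .
\]
Given the earlier layers, each remaining node joins $X_{j+1}$ independently with probability at least $\frac12\min\{1,B_r|X_j|/\nu\}$. So $|X_{j+1}|\ge\frac18\min\{\nu,B_r|X_j|\}$ as long as at most $\nu/4$ nodes have been reached. This continues until the first $t$ with $|X_t|\ge\nu/8$. As $\nu/|X_0|\le8Q^{r+1}$, we have $2\le t\le\ell_r-2$.

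The \emph{parent} of a node in $X_{j+1}$ is the target of its first pointer into $X_j$. The layers depend only on which layer each pointer lands in. Hence, given the layers, the parents are independent and uniform in the preceding layer. If an exit position points into $X_t$, its candidate follows parents down to $X_0$.

Fix $i\in\{0,1\}$ and $Z\subseteq X_i$, and let $\alpha_j$ be the fraction of $X_j$ descending from $Z$. Given $\alpha_{j-1}$, the value $\alpha_j$ is an average of $|X_j|$ independent indicators with mean $\alpha_{j-1}$. Applying Hoeffding's lemma layer by layer gives
\[
\Pr[\alpha_t>\alpha_i+1/8]\le
\exp\Big(-\Omega\Big(1\Big/\sum_{j=i+1}^t|X_j|^{-1}\Big)\Big)
=e^{-\Omega(B_r|X_i|)} .
\]
The constant here is absolute and $B_r$ is large, so we can take a union bound over all $2^{|X_i|}$ sets $Z$.

Now consider an exit position with target $r$. At most $65aN_j+O(b^{0.9}n_j)\le200an_j$ exit positions target any level $j$. The earlier candidates thus use at most $200an_r$ entry positions into $V_r$, and at most $200a\sum_{j\ge r}n_j\ell_j$ transit positions. The sum is $O(B_rn_r)$, with a constant that depends only on $Q$. For small $\eta$, the two totals are therefore at most $|X_0|/8$ and $|X_1|/8$.

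Among the routes from $X_t$, a used entry position blocks only descendants of one node of $X_0$. A used transit position blocks only descendants of one node of $X_1$. By the bound on $\alpha_t$, at most half of $X_t$ is blocked. The exit position points to an unblocked node of $X_t$ with probability at least $1/16$.
\end{proof}

Thus the successes dominate independent trials with success probability $1/16$. In particular, w.o.p.\ at most $\delta n/b^3$ bins are deficient, and in a dense system none is.

\subsection{Bounding the Load}

Let $\mathcal H_r$ consist of $s$, the offsets, and the values of $g$ on labeled positions, with one exception: for an entry position into a level $j\ge r$, it reveals only $j$. This information determines the wires as sequences of positions. It also determines which wires into $V_r$ are active. Given $\mathcal H_r$, those wires end at independent uniform bins of $V_r$. So each of the three counts comes from a balls-into-bins experiment.

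\begin{lemma}\label{lem:throw}
Throw $O(b|V|)$ balls uniformly into a set $V$ of bins. Call a bin atypical if its count $x_v$ differs from the mean by more than $\zeta b/2$. W.o.p., $\sum_{v\text{ atypical}}(b+x_v)^3\le\delta n$, and in a dense system no bin is atypical.
\end{lemma}
\begin{proof}
Each bin contributes $e^{-\Omega(b)}$ to the expectation of the sum. This settles the dense case. In the sparse case, all counts are at most $\log^2n$ w.o.p. After truncating them at that value, each ball changes the sum by at most $O(\log^6n)$. By McDiarmid's inequality, the truncated sum is w.o.p.\ within $n^{2/3}\le\delta n/2$ of its mean.
\end{proof}

Define $\mass(v)=b+s_v+c_v+I_v$.

\begin{lemma}\label{lem:bad}
W.o.p., the following hold.
\begin{enumerate}
\item[(a)] For $r\ge1$ and $v\in V_r$, the mean $\E[I_v\mid\mathcal H_r]$ is within $\zeta b/2$ of $\bar I_r$.
\item[(b)] $\sum_{v\text{ bad}}\mass(v)^3=O(b\delta n)$ and $\sum_{v\text{ marked}}\mass(v)^3=O(b^4\delta n)$.
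\item[(c)] In a dense system, no bin is bad.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:throw} to the counts $s_v$ and $c_v$. We prove (a) by induction on $r$, applying Lemma~\ref{lem:throw} to the counts $I_v$ of each level in turn.

In the levels already treated, a bad bin is deficient or has an atypical count, and typical counts are $O(b)$. So the cubed masses of these bad bins sum to $O(T\delta n)=O(b\delta n)\le N_T/4$. Only bad bins have fillers or activate a number of wires other than $F_v$, and each of these two errors is at most $2\mass(v)$.

Let $\Delta_r$ be the deviation of $\sum(s_v+c_v)$, taken over the levels $j\ge r$, from its mean $(b+\theta)N_r$. By conservation of balls, the number of active wires from levels below $r$ to levels at least $r$ is
\begin{equation}\label{eq:conserve}
(a-\theta)N_r-\sigma-\Delta_r\pm N_T .
\end{equation}
W.o.p., $|\Delta_r|\le\zeta bn_r/4$. All but at most $100wJ_r=O(b^{0.9}n_r)$ of these wires end in $V_r$. Comparing with \eqref{eq:nominal} proves (a) for level $r$.

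The induction also gives (c) and the first bound in (b). At most $\sum_{v\text{ bad}}\mass(v)$ moves are canceled, and a bin that is not bad has mass $O(b)$. This gives the second bound in (b).
\end{proof}

Next we analyze the repair graph. Let $o_v$ be the number of positions exposed by $v$. By Lemma~\ref{lem:bad}, w.o.p.\ $\sum_v(1+o_v)^3=O(n)$. Let $K(v)$ be the component of $v$, and let $\|K\|=\sum_{v\in K}(1+o_v)$. A component is marked if it contains a marked bin.

\begin{lemma}\label{lem:components}
In a sparse system, condition on everything except the values of $g$ on spare positions. Suppose that Lemma~\ref{lem:bad}(b) holds and that $s_v\le\log^2n$ for all $v$, as is the case w.o.p. Then:
\begin{enumerate}
\item[(a)] $\E\|K(v)\|=O(\Lambda^2)(1+o_v)$ for every $v$;
\item[(b)] $\E\sum_{K\text{ marked}}\|K\|^2=O(\Lambda^6b^4\delta n)$;
\item[(c)] w.o.p., every component has $O(1)$ independent cycles.
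\end{enumerate}
\end{lemma}
\begin{proof}
Let $\xi=N_T/(4n)=\Theta(1/\Lambda)$. The unmarked bins of $V_T$ expose nothing, so
\[
\sum_vo_v\le(1-3\xi)n\qquad\text{and}\qquad\sum_vo_v(o_v-1)\le\xi^2n .
\]
We count paths from $v$ to $v'$, allowing $v=v'$. A potential path specifies its bins and, for each edge, an exposed position of one endpoint. The positions are distinct, so each edge is present independently with probability $1/n$. An internal bin supplies $0$, $1$, or $2$ of its two edges. Summing over its identity and its positions, and dividing by $n$, gives a factor of at most $1$, $1-3\xi$, or $\xi^2$, respectively.

Bins of types $0$ and $2$ alternate along the path, separated by runs of type $1$. With $i$ bins of type $2$, there are at most four patterns of directions and at most $2i+2$ runs. Summing over the lengths of the runs, the total probability of all potential paths is at most
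\begin{equation}\label{eq:paths}
\frac{(1+o_v)(1+o_{v'})}{n}\cdot4\sum_{i\ge0}\xi^{2i}(3\xi)^{-2i-2}
\le\frac{(1+o_v)(1+o_{v'})}{\xi^2n}.
\end{equation}
For systems of edge-disjoint paths, these bounds multiply.

Part (a) follows by multiplying \eqref{eq:paths} by $1+o_{v'}$ and summing over $v'$. For (b), expand $\|K(v)\|^2$ as a sum over pairs $v',v''\in K(v)$. A minimal tree joining $v,v',v''$ consists of at most three paths, whose endpoints are these bins and at most one other. There are as many paths as endpoints other than $v$, and each endpoint $z$ carries a factor of at most $(1+o_z)^3$. Hence $\E\|K(v)\|^2=O(\Lambda^6)(1+o_v)^3$. Now sum over the marked bins.

For (c), let $t=\lceil2\kappa\rceil+2$. A component with at least $t$ independent cycles contains a subdivision of a multigraph with $k\le2t$ vertices and $k+t-1$ edges. There are $O(1)$ such multigraphs, and \eqref{eq:paths} is at most $n^{-0.9}$. Each multigraph therefore occurs with probability at most $n^{k-0.9(k+t-1)}\le n^{0.9-0.7t}$, which is negligible.
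\end{proof}

\begin{prop}\label{prop:load}
The final allocation is feasible w.o.p.
\end{prop}
\begin{proof}
In a dense system, no bin is marked. The bins outside $V_T$ have load $b$. If $\sigma>0$, the bins of $V_T$ have smaller loads. If $\sigma=0$, then $V_T$ is a single bin, and its load is $M-(n-1)b=b$.

In a sparse system, we check Hall's condition for Step 4. Let $U$ be a set of bins in one component. If $U$ has no marked bin, it spans at most $|U|$ edges, since each of its bins exposes at most one position. Otherwise, it spans at most $|U|+O(1)$ edges and has capacity at least $|U|-1+\lfloor b/2\rfloor$. So the repair succeeds.

Since $\sigma>0$, an unmarked bin holds at most $b-1$ unexposed balls. A marked bin starts with $4B\le b/4$ labeled balls. At most $b/4$ uncanceled moves end there, and wires passing through it do not change its load. So it holds at most $b/2$ unexposed balls. In both cases, the final load is at most $b$.
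\end{proof}

\subsection{Bounding Recourse}

\paragraph{Reducing to elementary changes.}
After padding, an update replaces one ball by another. Let $u$ and $u'$ be their first choices. Given the old vector $s$, we have $\Pr[u=v]=s_v/M$, and $u'$ is uniform. Given the old pair $(s,g)$ and the offsets, it follows that
\begin{equation}\label{eq:u}
\Pr[v\in\{u,u'\}]=O((1+o_v)/n).
\end{equation}
We consider three \defi{elementary changes} to $(s,g)$:
\begin{enumerate}
\item[(E1)] resample $g$ at one uniformly random labeled position;
\item[(E2)] resample $g$ at all spare positions of $u$ and $u'$;
\item[(E3)] decrement $s_u$ and increment $s_{u'}$.
\end{enumerate}
We call the two resulting executions \defi{worlds} $0$ and $1$. They are symmetric, with $u$ and $u'$ exchanging roles in (E3). The \defi{cost} of the change is the number of positions that are moved in exactly one world.

\begin{lemma}\label{lem:elementary}
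If each elementary change has expected cost $O(L^2)$, then the algorithm has expected recourse $O(L^2)$.
\end{lemma}
\begin{proof}
Let $P$ be the set of labeled positions whose balls differ across the update. Consider adding one ball to a bin. As the positions choose their balls, the two pools of remaining balls always differ by one extra ball. A position chooses differently only if it selects that ball, which has probability $O(1/\max\{s_v,b\})$. An update adds or removes $O(1)$ balls, including fillers, at $u$ and $u'$. Hence $\Pr[p\in P\mid s]=O(1/M)$ for each labeled $p$, and $\E|P|=O(1)$. The same holds given the new vector $s'$.

The arrays $g$ and $g'$ agree outside $P$ and the spare positions of $u,u'$. Let $g''$ have fresh values in those positions and agree with $g$ elsewhere. Pass from $(s,g)$ to $(s,g'')$, then to $(s',g'')$, and then to $(s',g')$, changing the positions of $P$ one at a time. Given $(s,s',u,u',P)$, every intermediate array is uniform, and each change to it is an independent resampling. By the bound on $\Pr[p\in P\mid s]$, the steps in $P$ cost $O(1)$ times the expected cost of (E1). The other steps are (E2), twice, and (E3).

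This accounts for the balls that keep their positions. Any other ball that changes bins either occupies a position of $P$ or is exposed at $u$ or $u'$, before or after the update. By \eqref{eq:u}, there are $O(1)$ such balls in expectation.
\end{proof}

\paragraph{The last active wire is usually express.}
For $r<T$, call $v\in V_r$ \defi{centered} if it activates exactly $\lfloor D_r\rfloor-w$ local wires. Call it \defi{loose} if it is deficient, if it has fewer than $3w$ express wires, or if one of its counts differs from its mean by more than $b^{0.75}$. For $I_v$, we use the mean given $\mathcal H_r$.

Call level $r$ \defi{large} if $b^{0.2}n_r\ge\log^2(bn)$. The large levels form an initial segment. If some level is not large, then $b$ and $N_T$ are at most polylogarithmic in $n$. In that case $L=\Omega(\log n/\log\log n)$, and only $O(\log\log n)=O(L)$ levels are not large.

\begin{lemma}\label{lem:centered}
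W.o.p., every large level $r<T$ has at most $8b^{-0.3}n_r$ loose bins, and all its other bins are centered.
\end{lemma}
\begin{proof}
There are eight reasons to be loose, counting the two directions of deviation separately. Fix a reason and a set of $k=\lceil b^{-0.3}n_r\rceil$ bins. All of them are loose for that reason with probability $e^{-\Omega(k\sqrt b)}$. This follows from Lemma~\ref{lem:wires} for the first two reasons, and from a Chernoff bound on the total count for the others. A union bound over $2^{n_r}$ sets leaves $e^{-\Omega(b^{0.2}n_r)}$, which is negligible.

Suppose that the mean inflow at level $r$ is $\bar I_r\pm O(b^{0.75})$. Then a bin that is not loose has $|F_v-D_r|=O(b^{0.75})\le w$, so it is centered. We verify this supposition by induction. It is trivial for $r=0$.

If $r$ is a station, then all the wires counted in \eqref{eq:conserve} end in $V_r$. Since the level is large, $|\Delta_r|\le b^{0.75}n_r$ w.o.p., which suffices. Otherwise, only local wires from $V_{r-1}$ end in $V_r$. All but an $8b^{-0.3}$ fraction of $V_{r-1}$ is centered, so the number of active wires into $V_r$ is $n_{r-1}(D_{r-1}-w\pm O(b^{0.7}))$. Since $J_r=J_{r-1}+n_{r-1}$, this equals $n_r(\bar I_r\pm O(b^{0.7}))$. Neither estimate uses the error from the previous level, so the errors do not accumulate.
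\end{proof}

\paragraph{Tracking the difference between the worlds.}
Fix an elementary change. A wire or relief position that involves the resampled position is regarded as different in the two worlds. Let $Y_v$ be the sum of three terms: the change in $s_v$, the number of active relief positions ending at $v$ in only one world, and the number of wires of $v$ that exist in only one world. A wire is \defi{red} if it is active in exactly one world. Let $X_v$ be the number of red wires ending at $v$.

\begin{lemma}\label{lem:Y}
We have $\E\sum_vY_v=O(1)$.
\end{lemma}
\begin{proof}
Only (E1) requires an argument. Let $p$ be the resampled position. If neither world's candidate for an exit position contains $p$, then each is a route in both worlds, so the two coincide. Since $p$ is independent of each world taken alone, a candidate to level $r$ changes with probability $O(\ell_r/(Bn))$.

An unchanged candidate can be a wire in just one world only if it meets a changed candidate in the other. Wires are disjoint, so each changed candidate to level $r$ accounts for $O(\ell_r)$ differences. There are $O(Bn_r)$ such candidates. The expected total is $O(\sum_r\ell_r^2n_r/n)=O(1)$.
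\end{proof}

\begin{lemma}\label{lem:red}
The expected number of red wires is $O(L)$.
\end{lemma}
\begin{proof}
The two lists of a bin $v$ differ by $O(Y_v)$ insertions and deletions, and its two values of $F_v$ differ by at most $X_v+Y_v$. So at most $X_v+O(Y_v)$ red wires leave $v$. Let $p_r$ be the expected number of red wires ending in $V_r$. Summing over the levels below $r$ and using Lemma~\ref{lem:Y} gives $p_r=O(1)$.

Let $r<T$ be large, and condition on $\mathcal H_r$ in both worlds. This determines the red wires into $V_r$, and each of them ends at a uniform bin $v$. W.o.p., in each world at most an $8b^{-0.3}$ fraction of $V_r$ is loose for a reason already revealed. Given $v$, the count $I_v$ in either world is a binomial variable plus at most one, so it makes $v$ loose with probability $e^{-\Omega(\sqrt b)}$. By Lemma~\ref{lem:centered}, $v$ is centered in both worlds with probability at least $1/2$.

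A bin that is centered in both worlds emits only $O(Y_v)$ red local wires. So, if $r+1$ is not a station, then up to negligible events
\[
p_{r+1}\le p_r/2+O\Big(\E\sum_{v\in V_r}Y_v\Big).
\]
This applies to all but $O(L)$ levels, and each of the others has $p_{r+1}=O(1)$. Summing gives $\sum_rp_r\le\frac12\sum_rp_r+O(L)$.
\end{proof}

It remains to show that the difference between the worlds almost never reaches a bad bin. Let $\Xi$ be the sum of $X_v+Y_v$ over the bins that are bad in at least one world. Call a quantity \defi{tiny} if it is at most $\sqrt\delta\,(b\Lambda)^{O(1)}$. Since the exponent does not depend on $A$, we can choose $A$ so that every tiny quantity below is at most one.

\begin{lemma}\label{lem:tiny}
In a sparse system, $\E\,\Xi$ is tiny.
\end{lemma}
\begin{proof}
By symmetry, it suffices to consider the bins that are bad in world $0$. Condition as in the previous proof. By Lemma~\ref{lem:bad}, a red wire into $V_r$ ends at a bad bin with probability $O(b\delta n/n_r)+e^{-\Omega(b)}=O(b\delta\Lambda)$. Together with Lemma~\ref{lem:red}, this handles the terms $X_v$.

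For (E2), all $Y_v$ vanish. For (E3), they are supported on $u$ and $u'$, and we apply \eqref{eq:u} and Lemma~\ref{lem:bad}(b).

For (E1), consider the undirected graph that joins the bin of each labeled position $p$ to $g(p)$ in world $0$. Let $\Gamma(v)$ be the set of bins within distance $3\ell$ of $v$. We claim that $Y_v>0$ only if $\Gamma(v)$ contains the bin of the resampled position or its new value. This is clear for relief positions. For wires, follow a candidate of $v$ until it meets a changed candidate, follow that candidate back to its source, and then follow the version of it that contains the resampled position. Until this walk first uses the resampled position, it exists in world $0$. This proves the claim.

The two bins in the claim are uniform and independent of world $0$, and $Y_v=O(b)$. By Cauchy--Schwarz,
\[
\E\sum_{v\text{ bad}}Y_v\le\frac{O(b)}{n}\,\E\sum_{v\text{ bad}}|\Gamma(v)|
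\le O(b)\sqrt{b\delta\cdot\max_v\E|\Gamma(v)|^2}.
\]
Explore $\Gamma(v)$ by breadth-first search, stopping if $n/2$ bins are reached. Each bin has $4B$ outgoing edges, and its number of new incoming edges is dominated by $\mathrm{Bin}(4Bn,2/n)$. Comparison with the corresponding branching process gives $\E|\Gamma(v)|^2\le b^{O(\ell)}=(b\Lambda)^{O(1)}$.
\end{proof}

\begin{prop}\label{prop:cost}
Each elementary change has expected cost $O(L^2)$.
\end{prop}
\begin{proof}
Each wire has length $O(L)$, so the red wires cost $O(L^2)$ by Lemma~\ref{lem:red}. In a dense system, w.o.p.\ nothing is canceled or repaired, and we are done. We show that in a sparse system the remaining costs are tiny.

\emph{Cancellations.} Consider a move that is active in both worlds and canceled in only one. It ends at a bin $v$ that is bad in exactly one world. Such a bin has $X_v+Y_v\ge1$, and at most $b/4$ of these moves end there. So there are at most $b\Xi$ such moves, and they cost at most $\ell b\Xi$. At most $\Xi$ other canceled moves differ between the worlds. Hence the marks differ at $O(b\Xi)$ bins.

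\emph{Repairs under (E1) and (E3).} Let $U$ consist of the bins whose marks differ and the marked bins whose sizes differ. Only bins of $U$ expose different positions in the two worlds. Let $\bar o_v$ be the larger of the two values of $o_v$. If the marks of $v$ differ, then $v$ is not bad in one world, so $\bar o_v\le2b$. The other bins of $U$ lie in $\{u,u'\}$. By Lemma~\ref{lem:tiny}, \eqref{eq:u}, and Lemma~\ref{lem:bad}(b), the quantity $\E\sum_{v\in U}(1+\bar o_v)$ is tiny.

The set $U$ is independent of the values of $g$ on spare positions. A component of one world is repaired identically in the other unless it contains a bin of $U$, or contains $g(p)$ for a position $p$ exposed only in the other world. Such a value $g(p)$ is uniform and independent of the first world's repair graph. By Lemma~\ref{lem:components}(a), the expected cost is $O(\Lambda^2)\,\E\sum_{v\in U}(1+\bar o_v)$, which is tiny.

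\emph{Repairs under (E2).} Here the marks agree. A marked component $K$ of world $0$ is unchanged unless it contains $u$, $u'$, or the new value of a position exposed by one of them. By \eqref{eq:u}, there are $O(1)$ such positions in expectation, and $K$ changes with probability $O(\|K\|/n)$ given world $0$. By symmetry and Lemma~\ref{lem:components}(b), the expected cost is $O(\Lambda^6b^4\delta)$, which is tiny.
\end{proof}

\subsection{Proving Theorem~\ref{thm:main}}

Part (a) follows from Proposition~\ref{prop:load}, Proposition~\ref{prop:cost}, and Lemma~\ref{lem:elementary}. For part (b), apply Theorem~\ref{thm:lower} with $d=2$. Since $b\ge C\log\Lambda$, we have $\beta\le b^2$, and so $\lambda\ge(L-1)/2$. The recourse is also at least one, so it is $\Omega(L^2)$. \qed

\section{Conjectures and Open Questions}

Theorem~\ref{thm:main}(a) assumes that the capacity exceeds the static threshold by a constant factor. It remains to determine the recourse as the load approaches the threshold itself. We also conjecture that Theorem~\ref{thm:lower} is tight for $d$-ary cuckoo hashing, that is, for $b=1$ and $d\ge C\log\Lambda$.

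Our lower bound compares the allocations of many sets under one random tape. It therefore says nothing about \emph{weak} history independence, where the adversary sees only one snapshot. Can a weakly history-independent algorithm achieve recourse $O(L)$?

Finally, we have bounded moves and not time. It would be interesting to know whether the Wired Funnel can be maintained in time close to its recourse, with little enough metadata to preserve the load factor.

\begin{thebibliography}{99}

\bibitem{BKSS} M.~A. Bender, W.~Kuszmaul, E.~Shi, and R.~Silver. History-independent load balancing. arXiv:2602.11953, 2026.

\bibitem{BKPTW} A.~Berger, W.~Kuszmaul, A.~Polak, J.~Tidor, and N.~Wein. Memoryless worker-task assignment with polylogarithmic switching cost. In \emph{ICALP}, 2022.

\bibitem{CRS} A.~Czumaj, C.~Riley, and C.~Scheideler. Perfectly balanced allocation. In \emph{RANDOM}, 2003.

\bibitem{DW} M.~Dietzfelbinger and C.~Weidling. Balanced allocation and dictionaries with tightly packed constant size bins. \emph{Theoretical Computer Science}, 380:47--68, 2007.

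\bibitem{FPSS} D.~Fotakis, R.~Pagh, P.~Sanders, and P.~Spirakis. Space efficient hash tables with worst case constant access time. \emph{Theory of Computing Systems}, 38:229--248, 2005.

\bibitem{HHMPR} J.~D. Hartline, E.~S. Hong, A.~E. Mohr, W.~R. Pentney, and E.~C. Rocke. Characterizing history independent data structures. \emph{Algorithmica}, 42:57--74, 2005.

\bibitem{KK} A.~Krapivin and W.~Kuszmaul. Optimal worst-case open addressing: Braided cuckoo hashing. arXiv:2610.33229, 2026.

\bibitem{Kus} W.~Kuszmaul. Strongly history-independent storage allocation: New upper and lower bounds. In \emph{FOCS}, 2023.

\bibitem{LLYZ} T.~Li, J.~Liang, H.~Yu, and R.~Zhou. Tight cell-probe lower bounds for dynamic succinct dictionaries. In \emph{FOCS}, 2023. arXiv:2306.02253.

\bibitem{McD} C.~McDiarmid. On the method of bounded differences. In \emph{Surveys in Combinatorics}, 1989.

\bibitem{Mic} D.~Micciancio. Oblivious data structures: Applications to cryptography. In \emph{STOC}, 1997.

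\bibitem{NSW} M.~Naor, G.~Segev, and U.~Wieder. History-independent cuckoo hashing. In \emph{ICALP}, 2008.

\bibitem{NT} M.~Naor and V.~Teague. Anti-persistence: History independent data structures. In \emph{STOC}, 2001.

\end{thebibliography}
\end{document}
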